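\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[margin=26mm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathcal E}
\newcommand{\WW}{\mathbf W}
\newcommand{\Rr}{\mathcal R}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Nn}{\mathcal N}
\newcommand{\Pp}{\mathcal P}
\newcommand{\BB}{\mathbb B}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[2]{\par\medskip\noindent\textcircled{\scriptsize #1}\ \textbf{#2}\ }

\swapnumbers
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\title{The Willmore Flow of Branched and Nodal Surfaces:\\ Finite-Energy Initial Data and Continuation through Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

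\begin{abstract}
We construct the Willmore flow of closed branched and nodal surfaces in $\R^n$, which answers a question of Lan, Martino and Rivi\`ere. The initial datum is any branched conformal immersion with square integrable second fundamental form. No smallness or symmetry is assumed. The branch points and nodes stay at rest, and for positive times the solution is smooth elsewhere. It satisfies the energy identity, and it is unique among flows that fix these points, are H\"older differentiable multivalued graphs near them, and do not concentrate curvature at the initial time.

The lifespan is bounded below in terms of the concentration of curvature. Restarting at singular times therefore gives a global flow, and the number of its singular times is bounded in terms of the initial total curvature. The proof adapts Gulyak's weighted Schauder method for clamped graphs, with the branch points in the role of the boundary.
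\end{abstract}

\section{Introduction}

Let $\Sigma$ be a closed oriented surface, not necessarily connected. Let $f\colon\Sigma\to\R^n$, $n\ge3$, be an immersion with metric $g$, area measure $\mu$, second fundamental form $A$ and mean curvature vector $H=\operatorname{tr}A$. Its \emph{Willmore energy} and its \emph{total curvature} are
\[
\W(f)=\frac14\int_\Sigma|H|^2\,d\mu,\qquad \E(f)=\int_\Sigma|A|^2\,d\mu .
\]
By the Gauss--Bonnet theorem, $\E-4\W$ is a topological constant. Up to a factor, the $L^2$-gradient flow of either functional is the \emph{Willmore flow}
\[
\partial_tf=-\WW(f),\qquad \WW(f)=\Delta H+g^{ik}g^{jl}A^\circ_{ij}\langle A^\circ_{kl},H\rangle ,
\]
where $\Delta$ is the Laplacian of the normal connection $\nabla$ and $A^\circ$ is the trace-free part of $A$.

Simonett \cite{Sim} proved that round spheres are stable under this flow. Kuwert and Sch\"atzle \cite{KS1,KS2,KS3} bounded the lifespan of a smooth solution in terms of the concentration of $|A|^2$, and proved convergence for spheres in $\R^3$ with $\W\le8\pi$. Above this threshold, Blatt \cite{Bla} found solutions that become singular in finite or infinite time.

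Several results allow rough initial data. Koch and Lamm \cite{KoL} treated entire graphs with small Lipschitz constant, and LeCrone, Shao and Simonett \cite{LSS} treated hypersurfaces of class $C^{1+\alpha}$. Gulyak \cite{Gul} solved the clamped problem for $C^{1+\alpha}$ graphs and for small Lipschitz graphs, without the fourth-order compatibility condition. Blatt and Schlierf \cite{BS} proved lifespan and smoothing estimates for general clamped immersions. Palmurella and Rivi\`ere studied weak conformal flows of spheres with small energy \cite{PR1}, and bounded the lifespan of smooth solutions by quantities that make sense for weak $W^{2,2}$ immersions \cite{PR2}. Lan, Martino and Rivi\`ere \cite{LMR} proved that smooth immersions are dense among weak ones, and pointed out that this allows one to define a flow for such data.

In all these works the initial surface is immersed. However, a sequence of immersions with bounded area and energy converges in general only to a surface with \emph{branch points} and \emph{nodes} \cite{CL,KL,Riv2}. This is therefore the kind of surface from which the flow has to be restarted at a singular time. The stationary equation near such points has been analysed in detail \cite{KS4,BR}. For the flow, Lan, Martino and Rivi\`ere ask in \cite[Open Question II.17]{LMR} whether a solution can be defined from a branched surface, or from a nodal surface. We show that both problems are well posed. As a consequence we obtain an analogue of Struwe's global harmonic map flow with finitely many singular times \cite{Str}.

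\subsection{The Initial Value Problem}

\emph{Initial data.} Following \cite{KL,CL}, we call $f\colon\Sigma\to\R^n$ a \emph{weak branched immersion} if, for some conformal structure and away from a finite set, $f$ is of class $W^{2,2}_{\rm loc}$ and $g=e^{2v}|dz|^2$ with $v\in L^\infty_{\rm loc}$, and if the area and $\E(f)$ are finite. By \cite[Theorem 3.1]{KL}, such a map extends continuously to $\Sigma$, and in a conformal coordinate centred at any point $p$,
\begin{equation}\label{eq:KL}
v=(m-1)\log|z|+v_0,\qquad v_0\in C^0\cap W^{1,2}.
\end{equation}
The integer $m=m(p)\ge1$ is the \emph{multiplicity}, that is, the density of the sheet through $p$. If $m(p)\ge2$, then $p$ is a branch point.

We fix a finite set $P\subset\Sigma$ that contains all branch points, and call its elements \emph{pins}. A \emph{nodal surface} is a weak branched immersion in which finitely many groups of points with a common image are identified. We treat it by including these points in $P$. The problem is then
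\begin{equation}\label{WF}\tag{WF}
\left\{\begin{aligned}
\partial_tf&=-\WW(f)&&\text{in }(\Sigma\setminus P)\times(0,T),\\
f&=f_0&&\text{on }P\times(0,T),\\
f_t&\to f_0&&\text{as }t\searrow0,
\end{aligned}\right.
\end{equation}
where $f_t=f(\cdot,t)$. The second line is dictated by the first in the following sense. A normal field $V$ along a surface in $\R^3$ satisfies $|V||A|\le|dV|$. Hence a Lipschitz normal velocity must vanish at every point near which $A$ is unbounded, such as the branch point of $z\mapsto(z^2,\operatorname{Re}z^3)$. Our solutions do have Lipschitz velocity for $t>0$. If $\WW$ is extended by continuity, they satisfy $\partial_tf=-\WW(f)$ at every point of $\Sigma$.

\medskip
\emph{Solutions.} Let $C_m$ be the flat cone obtained by adding a vertex $o$ to the connected $m$-fold cover of $\R^2\setminus\{0\}$. We write $x$ both for a point of $C_m$ and for its projection to $\R^2$, and put $r=|x|$ and $B_R=\{r<R\}\subset C_m$. Derivatives in $x$ are denoted by $D$.

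A \emph{regular surface} of exponent $\alpha\in(0,1)$ is a continuous map $f\colon\Sigma\to\R^n$ that is a smooth immersion on $\Sigma\setminus P$ and an $m(p)$-valued graph near each $p\in P$. The latter means that, after a rotation,
\begin{equation}\label{eq:regular}
f=f(p)+(x,u(x)),\qquad u(o)=0,\qquad |D^ku|\le C_k\,r^{1+\alpha-k}\quad(k\ge2),
\end{equation}
where $x$ is a homeomorphism from a neighbourhood of $p$ onto a neighbourhood of $o=x(p)$ in $C_{m(p)}$. Since $g$ is comparable to the cone metric, $p$ is a puncture of the conformal structure. So regular surfaces are weak branched immersions.

A \emph{pinned flow} on an interval $I$ is a family of regular surfaces, continuous on $\Sigma\times I$ and smooth on $(\Sigma\setminus P)\times I$, such that $(\partial_tf)^\perp=-\WW(f)$ off $P$ and $f|_P$ does not depend on $t$. We require \eqref{eq:regular} to hold locally uniformly in time: near each $(p,t_0)$ the rotation and the $C_k$ are independent of $t$, and $(x,t)$ is a homeomorphism onto a neighbourhood of $(o,t_0)$ in $C_{m(p)}\times I$. The flow is \emph{normal} if $\partial_tf=-\WW(f)$. A \emph{reparametrization} is a homeomorphism of $\Sigma$ that fixes each pin and is a diffeomorphism of $\Sigma\setminus P$.

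\medskip
\emph{Initial condition.} Let $\nu_f=f_\#\mu$, let $\BB_R(y)$ denote a closed ball in $\R^n$, and set
\[
\kappa(f,R)=\sup_{y\in\R^n}\int_{f^{-1}(\BB_R(y))}|A|^2\,d\mu,\qquad
d_F(f,\tilde f)=\inf_\phi\sup_\Sigma|\tilde f\circ\phi-f| ,
\]
where $\phi$ runs through the homeomorphisms of $\Sigma$ that fix each pin. A pinned flow on $(0,T)$ \emph{starts from} $f_0$ if
\begin{equation}\label{IC}\tag{IC}
\lim_{t\searrow0}d_F(f_t,f_0)=0\qquad\text{and}\qquad\lim_{R\searrow0}\limsup_{t\searrow0}\kappa(f_t,R)=0 .
\end{equation}
The fibres of $f_0$ are null sets, so $\kappa(f_0,R)\to0$ as $R\to0$.

\subsection{Goals and Methods}

We want to solve \eqref{WF}, to prove uniqueness, and to continue the solution past its singular times. There are two obstacles. First, the curvature may be unbounded at a branch point at all times. For the example $(z^2,\operatorname{Re}z^3)$ the integrals $\int|\nabla^2A|^2$ and $\int|A|^6$, on which the estimates of \cite{KS2} rest, are infinite. Second, the initial surface need not be a Lipschitz graph at any scale.

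Our starting point is the method of Gulyak \cite{Gul}. The principal coefficients of the graph equation depend only on the gradient, and the remainder consists of terms $D^3u\star D^2u$ and $D^2u\star D^2u\star D^2u$. He therefore works in Belonosov's H\"older spaces \cite{Bel}, in which all derivatives beyond the first may blow up at $t=0$. For long times he restarts this local theory on intervals of fixed length, and recovers its smallness hypothesis by interpolation with a weak norm controlled by the energy. We use both parts of this scheme.

\begin{itemize}
\item[\textcircled{\scriptsize1}] We use the distance to $P$ as the weight. The same structure then absorbs the blow-up of curvature at the pins. This requires a Schauder theory for $\partial_t+\Delta^2$ on $C_m$ with a Dirichlet condition at the vertex. We obtain it by Widman's hole filling and Campanato's iteration; see \cite{Gia} for both.
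\item[\textcircled{\scriptsize2}] If the curvature is not concentrated, the smallness hypothesis is recovered after one time step \emph{at twice the original scale}. Iteration gives control at scale $t^{1/4}$, however small the initial scale was. This allows initial data of finite energy.
\item[\textcircled{\scriptsize3}] For uniqueness we estimate the $L^2$-distance of two solutions, in the spirit of Kotschwar's energy method \cite{Kot}. The errors at the pins are controlled by a Hardy inequality, which holds because of the gain $r^\alpha$ in \eqref{eq:regular}.
\end{itemize}

\subsection{Main Results}

The first theorem answers the question of \cite{LMR} for both branched and nodal surfaces.

\begin{thm}[Local Existence and Uniqueness]\label{thm:main1}
For every $\bar m\ge1$ there is $\alpha_0\in(0,1)$, and for every $\alpha\in(0,\alpha_0)$ there is $\eps_0=\eps_0(n,\bar m,\alpha)>0$, with the following property. Let $f_0$ be a weak branched immersion with multiplicities at most $\bar m$, and let $P$ be a finite set containing its branch points. Choose $R>0$ such that
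\begin{equation}\label{eq:R}
\kappa(f_0,R)<\eps_0\quad\text{and distinct points of $f_0(P)$ have distance at least $R$}.
\end{equation}
Every sufficiently small $R$ qualifies. Put $T=(R/40)^4$.
\begin{enumerate}
\item[(a)] \textbf{(Existence)} There is a normal pinned flow of exponent $\alpha$ on $(0,T)$ that starts from $f_0$. Moreover, $\nu_{f_t}\to\nu_{f_0}$ as $t\searrow0$.
\item[(b)] \textbf{(Smoothing)} Let $d$ be the intrinsic distance to $P$ and $\rho=\min\{d,t^{1/4}\}$. Then
\begin{equation}\label{eq:smoothing}
|\nabla^kA|\le C_k\,t^{-\alpha/4}\rho^{\alpha-1-k}\quad(k\ge0),\qquad|\WW|+\rho|\nabla\WW|\le C\rho/t ,
\end{equation}
with constants depending only on $n,\bar m,\alpha$ and $k$.
\item[(c)] \textbf{(Energy identity)} For $0<t<T$,
\[
\E(f_t)+2\int_0^t\!\!\int_\Sigma|\WW|^2\,d\mu\,ds=\E(f_0).
\]
\item[(d)] \textbf{(Uniqueness)} Any two pinned flows starting from $f_0$, of any exponents, agree up to reparametrization as long as both exist. If both are normal, the reparametrization can be chosen independent of time.
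\end{enumerate}
\end{thm}
\begin{proof}
See Theorems \ref{thm:exist} and \ref{thm:unique}.
\end{proof}

The second theorem applies in particular to every smooth closed initial surface.

\begin{thm}[Global Existence]\label{thm:main2}
Let $f_0$ be a weak branched immersion. There are a constant $\eps_0>0$ depending only on $n$ and $\E(f_0)$, times
\[
0=\tau_0<\tau_1<\dots<\tau_N<\tau_{N+1}=\infty,\qquad N\le\E(f_0)/\eps_0,
\]
and weak branched immersions $f_t$, $t\ge0$, with the following properties. The domain of $f_t$ may change at the times $\tau_i$ and may become empty at $\tau_N$.
\begin{enumerate}
\item[(a)] \textbf{(Regular intervals)} On $(\tau_i,\tau_{i+1})$, $f_t$ is the unique flow starting from $f_{\tau_i}$ whose pins are the branch points of $f_{\tau_i}$. The energy identity holds on $[\tau_i,\tau_{i+1})$.
\item[(b)] \textbf{(Continuity)} The measures $\nu_{f_t}$ are weakly continuous on $[0,\infty)$.
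\item[(c)] \textbf{(Energy drop)} $\E(f_{\tau_i})\le\lim_{t\nearrow\tau_i}\E(f_t)-\eps_0$ for $1\le i\le N$.
\end{enumerate}
The same holds if finitely many further points, such as the nodes, are pinned at each stage.
\end{thm}
\begin{proof}
See Section \ref{sec:global}.
\end{proof}

Two comments on the scope of these results are in order. First, Rivi\`ere's divergence form of the equation \cite{Riv1} is not asserted to hold across $P$, where it may carry a residue. This already happens for the inverted catenoid, which is a stationary nodal solution of \eqref{WF}. Second, $f_{\tau_i}$ is obtained as a limit along a sequence of times. Its measure is independent of the sequence, but we do not prove this for its parametrization.

\subsection{Outline}

Section \ref{sec:structure} records the structure of the equation for normal graphs. In Section \ref{sec:compare} we write one solution as a graph over another and estimate their distance. Section \ref{sec:linear} contains the linear theory. Theorem \ref{thm:main1} is proved in Section \ref{sec:local} and Theorem \ref{thm:main2} in Section \ref{sec:global}. The Appendix contains two lemmas on weak branched immersions.

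\section{Willmore Flow of Normal Graphs}\label{sec:structure}

Unless stated otherwise, constants $C$ depend only on $n,\bar m,\alpha$, and ``$\delta$ small'' means that $\delta$ lies below a threshold depending only on these numbers. The symbol $\star$ denotes a linear combination of contractions.

Let $f$ be a smooth immersion and $w$ a normal field with $|\nabla w|+|w||A|\le1/10$. Quantities belonging to $\hat f=f+w$ carry a hat. Let $\hat\pi$ be the projection onto the normal space of $f$ along the tangent plane of $\hat f$. For graphs over a plane, the following decomposition is the one used in \cite{KoL,Gul}.

\begin{lemma}[Structure]\label{lem:structure}
With smooth functions $a,b$ of $\nabla w$ and $w\otimes A$,
\begin{align}
\hat\pi\hat A&=\nabla^2w+a\star A+b\star w\star\nabla A,\label{eq:Ahat}\\
\hat\pi\WW(\hat f)&=\WW(f)+\hat g^{ik}\hat g^{jl}\nabla_j\nabla_i\nabla_k\nabla_lw+\Rr(w,\nabla w;Z).\label{eq:What}
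\end{align}
Here $Z=(\nabla^2w,\nabla^3w,A,\dots,\nabla^3A)$, and $\Rr$ is a universal smooth function that vanishes when $w$ and its derivatives vanish. If $A,\dots,\nabla^3A$ vanish, then
\begin{equation}\label{eq:Rflat}
\Rr=a_1(\nabla w)\star\nabla^3w\star\nabla^2w+a_2(\nabla w)\star\nabla^2w\star\nabla^2w\star\nabla^2w .
\end{equation}
In particular, the partial derivatives of $\Rr$ with respect to $w,\dots,\nabla^3w$ vanish at $Z=0$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eq:dfhat}
d\hat f=df\circ(I-\langle w,A\rangle)+\nabla w .
\end{equation}
So, in a frame adapted to $f$, the metric and the projections of $\hat f$ are smooth functions of $\nabla w$ and $w\otimes A$. Differentiating once gives \eqref{eq:Ahat}. After two more differentiations, $\nabla^4w$ appears only in $\hat\pi\hat\Delta\hat H$, as $\hat g^{ij}\hat g^{kl}\nabla^4_{ijkl}w$. Reordering the derivatives produces lower-order terms containing $A$. This gives \eqref{eq:What}. If $A,\dots,\nabla^3A$ vanish, $\Rr$ is a polynomial in $\nabla^2w,\nabla^3w$ with coefficients depending on $\nabla w$. It scales like $(\text{length})^{-3}$, which leaves only the terms in \eqref{eq:Rflat}.
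\end{proof}

A family $\hat f$ moves by Willmore flow, up to tangential motion, exactly when $\hat\pi(\partial_t\hat f+\WW(\hat f))=0$. For a graph $u$ over a fixed surface $f_*$ this reads
\begin{equation}\label{G}\tag{G}
\partial_tu=-\hat\pi\WW(f_*+u).
\end{equation}
If instead $f$ itself moves with normal velocity $-\WW(f)$, then $(\partial_tw)^\top=w\star\nabla\WW(f)$, and we obtain
\begin{equation}\label{D}\tag{D}
\partial_t^\perp w+\hat g^{ik}\hat g^{jl}\nabla_j\nabla_i\nabla_k\nabla_lw+\Rr'(w,\nabla w;Z)=0 .
\end{equation}
Here $\partial_t^\perp$ is the covariant derivative along normal trajectories, and $\Rr'$ has the same properties as $\Rr$.

Away from $P$ we use the classical \emph{local Schauder estimates} for fourth-order parabolic systems \cite{Eid,Sol}. They bound the $C^{4+\alpha,1+\alpha/4}$-norm of a solution on a cylinder by its $L^2$-norm and the $C^{\alpha,\alpha/4}$-norm of the right-hand side on a larger cylinder. The $C^{4+\alpha}$-norm of the initial value enters if that cylinder reaches the initial time. Consider a solution of \eqref{G} over a plane that is $M$-close in $C^{4+\alpha,1+\alpha/4}$ to an affine function of small slope, with $M$ small. Differentiating the equation gives $|D^ku|\le C_kM$ for all $k\ge2$ on smaller cylinders.

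\section{Graph Representations and \texorpdfstring{$L^2$}{L2}-Estimates}\label{sec:compare}

Let $\Hh(B_R)$ be the space of $u\in W^{2,2}(B_R\setminus\{o\})$ with $u(o)=0$. The disc $B_1\subset C_m$ is bi-Lipschitz equivalent to a planar disc. For $2<q<\infty$ the Sobolev and Morrey inequalities therefore give
\[
\|Du\|_{L^q(B_1)}\le C_q\|Du\|_{W^{1,2}(B_1)},\qquad|u|\le C_q\,r^{1-2/q}\|Du\|_{L^q(B_1)} .
\]
Taking $q>4/\alpha$ we obtain the Hardy inequality
\begin{equation}\label{H}\tag{H}
\Big(\int_{B_1}r^{\alpha-3}|u|\Big)^2+\int_{B_1}\big(r^{\alpha-4}|u|^2+r^{\alpha-2}|Du|^2\big)\le C\int_{B_1}\big(|D^2u|^2+|Du|^2\big).
\end{equation}
The letter $\ell$ will denote a linear function $\ell(x)=Mx$ on $C_m$. If $u\in\Hh(B_R)$ and $M$ is the mean of $Du$, the same inequalities and Poincar\'e's inequality give
\begin{equation}\label{P}\tag{P}
\sup_{B_R}|u-\ell|+\|D(u-\ell)\|_{L^2(B_R)}\le C(m)\,R\,\|D^2u\|_{L^2(B_R)} .
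\end{equation}

We now quantify the regularity of a regular surface $f$ at a scale $\lambda>0$. Let $d$ be the intrinsic distance to $P$, with $d=\infty$ on components without pins, and put
\[
\rho=\min\{d,\lambda\},\qquad\omega=(\rho/\lambda)^\alpha .
\]
We call $f$ \emph{$(\delta,\lambda)$-flat} if distinct pins have intrinsic distance at least $20\lambda$ and
\begin{equation}\label{eq:flat}
|\nabla^kA|\le\delta\,\omega\,\rho^{-1-k}\qquad\text{for }0\le k\le6 .
\end{equation}
This property is preserved when $\delta$ is increased or $\lambda$ is decreased. Given $\delta$, every regular surface is $(\delta,\lambda)$-flat for small $\lambda$, by \eqref{eq:regular}. Along a pinned flow, one $\lambda$ works on each compact time interval.

\begin{lemma}[Graph patches]\label{lem:patch}
Let $f$ be $(\delta,1)$-flat with $\delta$ small.
\begin{enumerate}
\item[(a)] Every $q\notin P$ has a neighbourhood that is a graph of slope at most $C\delta$ over the disc of radius $\rho(q)/2$ in the tangent plane at $q$.
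\item[(b)] The pins have disjoint neighbourhoods $D_p$ that are graphs of functions $u_p$ on $B_8\subset C_{m(p)}$, with $|D^ku_p|\le C\delta r^{1+\alpha-k}$ for $0\le k\le8$.
\end{enumerate}
\end{lemma}

\begin{proof}
As in Langer \cite{Lan}, we invert the projection to the tangent plane over growing discs. This is possible as long as the slope stays below $1/10$ and no further pin is met. In (a) we have $|A|\le C\delta/\rho(q)$ on the patch, so the slope stays below $C\delta$.

In (b) we start from \eqref{eq:regular}, written over the tangent plane at $p$, so that $Du_p(o)=0$. While $r\le9$ and the slope is at most $1/10$, the graph stays within intrinsic distance less than $10$ of $p$. Thus $r\le d\le1.01\,r$ on it. Hence $|D^2u_p|\le C\delta r^{\alpha-1}$ and $|Du_p|\le C\delta r^\alpha$, and the construction continues. Different sheets cannot merge, by uniqueness of lifts. The higher derivatives are bounded by \eqref{eq:flat}.
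\end{proof}

Note that a connected subset of $\Sigma$ that contains the centre of a patch stays inside the patch if its image lies in a concentric ball of smaller radius.

\begin{lemma}[Matching]\label{lem:match}
Let $f,\tilde f$ be $(\delta,\lambda)$-flat with $\delta$ small and $f=\tilde f$ on $P$. Suppose that $|\tilde f\circ\phi-f|\le\delta\lambda$ for a homeomorphism $\phi$ fixing each pin. Then there are a reparametrization $\psi$ and a normal field $w$ along $f$ with $\tilde f\circ\psi=f+w$ and
\begin{equation}\label{eq:w}
|w|\le C\delta\rho,\qquad|\nabla w|\le C\delta,\qquad|\nabla^kw|\le C\delta\omega\rho^{1-k}\quad(2\le k\le4).
\end{equation}
Higher derivatives of $w$ are bounded in terms of those of $A$ and $\tilde A$. If $\tilde f\circ\phi=f$, then $\psi=\phi$. If $f,\tilde f$ are pinned flows, $\lambda$ is continuous in $t$ and $\phi$ is fixed, then $\psi$ and $w$ are smooth in $t$ off $P$.
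\end{lemma}

\begin{proof}
We may take $\lambda=1$. After transporting the smooth structure of $\tilde f$ by $\phi$, we may also take $\phi=\mathrm{id}$.

\step{1}{Away from the pins.}
Let $d(q)\ge1$. Then $\tilde d(q)\ge1/2$. Otherwise some path from a pin $p$ to $q$ would have its $f$-image in $\BB_{1/2+\delta}(f(p))$, so it would stay in $D_p$ and give $d(q)<1$. The $f$-patch of radius $1/10$ at $q$ is connected, and hence contained in the $\tilde f$-patch of radius $1/4$ at $q$. So the first graph lies within distance $\delta$ of the second, and their planes make an angle at most $C\delta$. The normal space of $f$ at $q$ therefore meets the second graph transversally in exactly one point. We call it $\tilde f(\psi(q))=f(q)+w(q)$. Then $|w(q)|\le C\delta$, and the $\tilde g$-distance from $q$ to $\psi(q)$ is at most $C\delta$.

\step{2}{Near a pin.}
By connectedness, the part $\{r\le6\}$ of $D_p$ lies in $\tilde D_p$. By Step 1, the tangent planes of $f$ and $\tilde f$ at $p$ make an angle at most $C\delta$. So both surfaces are graphs over $B_7$ with respect to the same plane, of functions $u,\tilde u$ that have slope at most $C\delta$ and vanish at $o$. On the connected annulus $\{d\ge1,\ r\le5\}$, the map $\psi$ is $C\delta$-close to a single deck transformation of $C_{m(p)}$. We relabel the sheets of $\tilde u$ so that this is the identity.

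Since $|u-\tilde u|\le C\delta r$, the normal space at $(x,u(x))$ meets the graph of $\tilde u$ over the disc of radius $|x|/4$ about $x$ transversally in exactly one point. This extends $\psi$ and $w$ to $B_5$, with $\psi(p)=p$ and $|w|\le C\delta r$.

\step{3}{Estimates and bijectivity.}
The tangent planes at $q$ and $\psi(q)$ are $C\delta$-close. By \eqref{eq:dfhat}, $|\nabla w|\le C\delta$, and $\psi$ is a local diffeomorphism off $P$ with $|\psi^*\tilde g-g|_g\le C\delta$. The remaining bounds follow by solving \eqref{eq:Ahat} for $\nabla^2w$ and differentiating.

The map $\psi$ is proper on $\Sigma\setminus P$ and preserves components, so it is a covering of each component. Every component contains a point with $\tilde d\ge3$. If $q,q'$ are preimages of such a point, Step 1 applies to both, so they are joined by a path of $\tilde g$-length at most $C\delta$. The $f$-image of this path has diameter at most $C\delta$. Thus $q'$ lies in the $f$-patch at $q$, where $f+w$ is injective. Hence $q=q'$ and the covering has one sheet.

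The last two assertions follow from the local uniqueness of the intersection points and the implicit function theorem.
\end{proof}

\begin{lemma}[$L^2$-estimate]\label{lem:L2}
Let $f,\tilde f$ be pinned flows on $[t_1,t_2]$. Suppose that they satisfy the hypotheses of Lemma \ref{lem:match} at each time, with $\delta$ small, a fixed $\phi$ and a continuous $\lambda(t)>0$. Then $y(t)=\int_\Sigma|w|^2\,d\mu$ satisfies
\[
y(t)\le y(t_1)\exp\Big(C\delta\int_{t_1}^t\lambda(s)^{-4}\,ds\Big).
\]
\end{lemma}

\begin{proof}
In \eqref{D} we write $\Rr'=\sum_{k=0}^3c_k\star\nabla^kw$, where $c_k$ is the mean, along the segment from $0$ to $w$, of the partial derivative of $\Rr'$ with respect to $\nabla^kw$. By Lemma \ref{lem:structure}, $c_k$ is a smooth function that vanishes at $Z=0$. If we rescale so that $\rho=1$ at a given point, then $|Z|+|\nabla Z|\le C\delta\omega$ there. Scaling back gives
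\[
|c_k|\le C\delta\omega\rho^{k-4},\qquad|\nabla c_3|\le C\delta\omega\rho^{-2}.
\]
Similarly, $|\hat g-g|\le C\delta$, $|\nabla^j\hat g|\le C\delta\omega\rho^{-j}$ for $j=1,2$, and $|\WW|\le C\delta\omega\rho^{-3}$.

Let $\eta_s$ be a cutoff that depends on $|f-f(p)|/s$ near each pin $p$, vanishes where this ratio is at most $1$, and equals $1$ where it is at least $2$ and elsewhere on $\Sigma$. We differentiate $\int\eta_s|w|^2d\mu$ and insert \eqref{D}. We integrate by parts twice in the principal term and once in the term containing $c_3$. Every integrand that contains a space or time derivative of $\eta_s$ is $O(s^{\alpha-2})$ and is supported on a set of area $O(s^2)$. Letting $s\to0$ we obtain
\[
y'+\int_\Sigma|\nabla^2w|^2\,d\mu\le C\delta\int_\Sigma\omega\big(|\nabla^2w|^2+\rho^{-2}|\nabla w|^2+\rho^{-4}|w|^2\big)\,d\mu .
\]
By Kato's inequality, the proof of \eqref{H} applies to $|w|$ and $|\nabla w|$ on each $D_p$. Moreover, $\|\nabla w\|_{L^2}^2\le2\|w\|_{L^2}\|\nabla^2w\|_{L^2}$. Hence the right-hand side is at most $C\delta\int(|\nabla^2w|^2+\lambda^{-4}|w|^2)\,d\mu$. For small $\delta$ this gives $y'\le C\delta\lambda^{-4}y$.
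\end{proof}

\begin{corollary}[Uniqueness for regular data]\label{cor:forward}
Let $f,\tilde f$ be pinned flows on $[t_1,t_2]$ with $\tilde f_{t_1}\circ\phi=f_{t_1}$ for a reparametrization $\phi$. Then $\tilde f_t\circ\psi_t=f_t$ for reparametrizations $\psi_t$. If both flows are normal, one can take $\psi_t=\phi$.
\end{corollary}

\begin{proof}
Both flows are $(\delta,\lambda)$-flat for a small constant $\lambda$. By uniform continuity, Lemma \ref{lem:L2} applies on an interval of fixed length after any time at which they agree, and it gives $w=0$ there. If both flows are normal, differentiating $\tilde f_t\circ\psi_t=f_t$ shows that $\partial_t\psi_t=0$.
\end{proof}

\section{Weighted Parabolic H\"older Spaces}\label{sec:linear}

A \emph{reference surface} is a regular surface $f_*$ with $|\nabla^kA_*|\le1$ for $k\le6$, on which the pins have disjoint neighbourhoods that are graphs of the zero function over $B_4$. We call these neighbourhoods the \emph{flat discs}. The operator $\Ll=(\nabla^2)^*\nabla^2$ acts on normal fields, and it equals $\Delta^2$ on the flat discs.

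Let $\rho=\min\{d,1\}$ and $T\le1$, and fix a small constant $c>0$. For $q\notin P$, let $Q(q,t)$ be the product of the graph patch of radius $c\rho(q)$ at $q$ with $[t-(c\rho(q))^4,t]\cap[0,T]$. For tensors on $(\Sigma\setminus P)\times[0,T]$ put
\[
\|h\|_{(s)}=\sup_{q,t}\ \rho(q)^{-s}\Big(|h(q,t)|+\rho(q)^\alpha[h]_{C^{\alpha,\alpha/4}(Q(q,t))}\Big).
\]
Then
\begin{equation}\label{eq:product}
\|h\star h'\|_{(s+s')}\le C\|h\|_{(s)}\|h'\|_{(s')},\qquad\|h\|_{(s)}\le\|h\|_{(s')}\quad\text{if }s\le s'.
\end{equation}
The Banach spaces $X_T$ and $Y_T$ of normal fields are defined by the norms
\[
\|u\|_X=\|u\|_{(1)}+\|\nabla u\|_{(0)}+\sum_{k=2}^4\|\nabla^ku\|_{(1+\alpha-k)}+\|\partial_tu\|_{(\alpha-3)},\qquad\|F\|_Y=\|F\|_{(\alpha-3)} .
\]
Elements of $X_T$ vanish at the pins, but their gradient there is free.

We first study the homogeneous equation at a vertex. Let $Q_R=B_R\times(t_0-R^4,t_0]$. A \emph{weak solution} of $\partial_tu+\Delta^2u=F$ in $Q_R$ is a function that is $L^2$ in time with values in $\Hh(B_R)$ and satisfies
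\[
\frac d{dt}\int u\,\varphi+\int D^2u\cdot D^2\varphi=\int F\varphi
\]
for all $\varphi\in\Hh(B_R)$ that vanish near $\partial B_R$. Linear functions are weak solutions with $F=0$.

\begin{lemma}[Decay at the vertex]\label{lem:decay}
There is $\alpha_0=\alpha_0(\bar m)\in(0,1)$ such that every weak solution $h$ in $Q_1$ with $F=0$ satisfies
\[
\inf_\ell\ \theta^{-3}\|h-\ell\|_{L^2(Q_\theta)}\le C\theta^{1+\alpha_0}\|h\|_{L^2(Q_1)}\qquad\text{for }0<\theta\le\tfrac12 .
\]
\end{lemma}

\begin{proof}
Let $\|h\|_{L^2(Q_1)}=1$. After mollifying in time we may assume that $h$ is smooth in $t$, so that $\partial_th$ is a weak solution too. We use cutoffs $\zeta(x,t)$ that are independent of $x$ near $o$. All terms containing $D\zeta$ or $D^2\zeta$ are then bounded by the interior estimates away from the vertex. Testing the equation with $\zeta h$ bounds $D^2h$ in $L^2$. Testing with $\zeta\partial_th$ then bounds $\partial_th$ in $L^2$ and $D^2h$ in $L^\infty_tL^2_x$. Finally we test the equation for $\partial_th$ with $\zeta\partial_th$. Shrinking the cutoff each time, we arrive at
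\begin{equation}\label{eq:cacc}
\sup_{t_0-1/16\le t\le t_0}\int_{B_{1/2}}\big(|D^2h|^2+|\partial_th|^2\big)\le C .
\end{equation}

Put $E(s)=\int_{B_s}|D^2h(\cdot,t_0)|^2$ for $s\le1/2$. At time $t_0$ we test with $\eta(h-\ell)$, where $\ell$ is given by \eqref{P} on $B_s$, and $\eta$ is supported in $B_s$ and equals $1$ on $B_{s/2}$. This gives
\begin{align*}
E(s/2)&\le C\big(E(s)-E(s/2)\big)^{1/2}E(s)^{1/2}+Cs^2E(s)^{1/2}\\
&\le\tfrac12E(s)+K\big(E(s)-E(s/2)\big)+Cs^4
\end{align*}
with $K=K(\bar m)$. Hence $E(s/2)\le\frac{K+1/2}{K+1}E(s)+Cs^4$. Iteration gives $E(s)\le Cs^{2\alpha_0}$ for some $\alpha_0(\bar m)\in(0,1)$. By \eqref{P} and \eqref{eq:cacc}, there is an $\ell$ with
\[
\|h(\cdot,t)-\ell\|_{L^2(B_\theta)}\le C\theta^{2+\alpha_0}+C\theta^4\qquad\text{for }t_0-\theta^4\le t\le t_0 .
\]
Integrating in $t$ proves the lemma.
\end{proof}

From now on $0<\alpha<\alpha_0$.

\begin{thm}[Weighted Schauder theory]\label{thm:linear}
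There are $T_0\in(0,1]$ and $C$, depending only on $n,\bar m,\alpha$, such that the following holds on every reference surface. For $T\le T_0$ and $F\in Y_T$, the problem
\[
\partial_tu+\Ll u=F\quad\text{off }P,\qquad u(\cdot,0)=0
\]
has a unique solution $u\in X_T$, and $\|u\|_X\le C\|F\|_Y$.
\end{thm}

\begin{proof}
\step{1}{Weak solution.}
Let $\Hh$ be the space of normal fields in $W^{2,2}(\Sigma\setminus P)$ that vanish on $P$. By \eqref{H}, $F$ is bounded in time with values in $\Hh^*$. Lions' theorem for the form $\int\langle\nabla^2u,\nabla^2\varphi\rangle$ gives a weak solution $u\in L^2(0,T;\Hh)$ with $u(\cdot,0)=0$. It is locally of class $C^{4+\alpha,1+\alpha/4}$ off $P$. We extend $u$ and $F$ by zero to negative times.

\step{2}{Decay at a pin.}
Fix $t_0\le T$ and a flat disc. For $R\le2$ put
\[
\Phi(R)=\inf_\ell R^{-3}\|u-\ell\|_{L^2(Q_R)},
\]
and let $\ell_R$ attain the infimum. Let $z$ be the weak solution in $Q_R$ with right-hand side $F$, zero initial value, and $z=|Dz|=0$ on $\partial B_R$. By \eqref{H} and scaling,
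\[
\int_{B_R}|F||z|\le C\|F\|_YR^\alpha\|D^2z\|_{L^2(B_R)}.
\]
The energy estimate gives $\|D^2z\|_{L^2(Q_R)}\le C\|F\|_YR^{2+\alpha}$, and so $\|z\|_{L^2(Q_R)}\le C\|F\|_YR^{4+\alpha}$. Applying Lemma \ref{lem:decay} to $u-z-\ell_R$ yields
\[
\Phi(\theta R)\le C\theta^{1+\alpha_0}\Phi(R)+C\theta^{-3}\|F\|_YR^{1+\alpha}.
\]
We fix $\theta$ with $C\theta^{\alpha_0-\alpha}\le1/2$ and iterate. With $M=\|F\|_Y+\|u\|_{L^2(Q_2)}$ we get $\Phi(R)\le CMR^{1+\alpha}$. Consequently $|D\ell_R-D\ell_{R/2}|\le CMR^\alpha$, and summation gives $|D\ell_R|\le CM$.

\step{3}{Weighted estimate.}
We apply the local Schauder estimates at scale $R$ to $u-\ell_R$ on $\{R/4<r<R\}$. If the cylinder reaches $t=0$, we may replace $\ell_R$ by $0$. Indeed, $u$ then vanishes on a fixed fraction of $Q_{2R}$, which gives $|D\ell_R|\le CMR^\alpha$. Away from the pins we apply the estimates to $u$ at unit scale. Together these show that $u\in X_T$ and
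\[
\|u\|_X\le C\big(\|F\|_Y+\sup|u|\big).
\]
The constant does not depend on $f_*$ or $T$, because all estimates are local. Since $u(\cdot,0)=0$, we have $|u|\le\min\{\rho,T\rho^{-3}\}\|u\|_X\le T^{1/4}\|u\|_X$. So the last term can be absorbed if $T_0$ is small.

\step{4}{Uniqueness.}
Let $u\in X_T$ be a solution with $F=0$. We multiply the equation by $u$ and integrate by parts outside the discs $B_s$. The boundary terms are $O(s^\alpha)$. Hence $\|u\|_{L^2}$ is nonincreasing, and $u=0$.
\end{proof}

We will also use a perturbed form of this estimate. On a flat disc consider
\begin{equation}\label{eq:P}
\Pp v=\partial_tv+\Delta^2v-\sum_{k=1}^4c_k\star D^kv,\qquad\|c_1\|_{(\alpha-3)}+\sum_{k=2}^4\|c_k\|_{(k-4)}\le C\delta .
\end{equation}
By \eqref{eq:product}, the sum in $\Pp v$ has $Y$-norm at most $C\delta\|v\|_X$. For small $\delta$ it follows that
\begin{equation}\label{eq:pert}
\|v\|_X\le C\|\Pp v\|_Y\qquad\text{if $v\in X_T$ is supported in $B_3$ and $v(\cdot,0)=0$.}
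\end{equation}

\section{Local Existence}\label{sec:local}

\subsection{Regular Initial Data}

\begin{thm}[Existence and doubling of the scale]\label{thm:local}
Let $\delta$ be small and let $f_0$ be $(\delta,1)$-flat. Then there is a pinned flow on $[0,T_0]$ with initial value $f_0$, and it has the following properties.
\begin{enumerate}
\item[(a)] For $T_0/4\le t\le T_0$, with $\rho=\min\{d,1\}$,
\[
|\nabla^kA|\le C_k\delta\rho^{\alpha-1-k}\quad(k\ge0),\qquad|\WW|+\rho|\nabla\WW|\le C\delta\rho .
\]
\item[(b)] There is $\eps_1=\eps_1(n,\bar m,\alpha,\delta)>0$ such that the following holds. Let $T_0/2\le t_1\le T_0$. If $\kappa(f_t,40)\le\eps_1$ for $t\le t_1$, and distinct points of $f_0(P)$ have distance at least $40$, then $f_{t_1}$ is $(\delta,2)$-flat.
\end{enumerate}
\end{thm}

\begin{proof}
\step{1}{The reference surface.}
In each $D_p$ we multiply $u_p$ by a cutoff that vanishes on $B_4$ and equals $1$ outside $B_5$. This gives a reference surface $f_*$ with $|\nabla^kA_*|\le C\delta$ for $k\le6$. Up to reparametrization, $f_0=f_*+u_0$, where the normal field $u_0$ equals $u_p$ on each $B_4$ and vanishes outside the discs $B_5$. As a time-independent field it satisfies $\|u_0\|_X\le C\delta$, by Lemma \ref{lem:patch}.

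\step{2}{The fixed point.}
Equation \eqref{G} reads $\partial_tu+\Ll u=\Nn(u)$, where $\Nn(u)=\Ll u-\hat\pi\WW(f_*+u)$. On the flat discs,
\begin{equation}\label{eq:N}
\Nn(u)=a_0(Du)\star D^4u+a_1(Du)\star D^3u\star D^2u+a_2(Du)\star D^2u\star D^2u\star D^2u
\end{equation}
with $a_0(0)=0$. By \eqref{eq:product}, the three terms have weights $\alpha-3$, $2\alpha-3$ and $3\alpha-3$, so they all lie in $Y_{T_0}$. Outside the flat discs we have $\rho=1$ and use Lemma \ref{lem:structure} directly. For $u,u'$ in a small ball of $X_{T_0}$ we obtain
\[
\|\Nn(0)\|_Y\le C\delta,\qquad\|\Nn(u)-\Nn(u')\|_Y\le C\big(\delta+\|u\|_X+\|u'\|_X\big)\|u-u'\|_X .
\]
Let $Gv$ be the solution given by Theorem \ref{thm:linear} for $F=\Nn(u_0+v)-\Ll u_0$. On the ball $\|v\|_X\le K\delta$, $K\ge1$, we have $\|Gv\|_X\le C\delta+CK^2\delta^2$, and $G$ has Lipschitz constant at most $CK\delta$. We choose $K$ large and then $\delta$ small. Then $G$ has a fixed point $v$, and $u=u_0+v$ solves \eqref{G} with $\|u\|_X\le C\delta$.

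\step{3}{Higher derivatives.}
On a cylinder of size comparable to $r$ at distance $r$ from a pin, we subtract from $u$ its affine Taylor polynomial in $x$ and rescale the graph to unit size. The result has norm at most $C\delta r^\alpha$. The local estimates give
\begin{equation}\label{eq:higher}
|D^ku|\le C_k\delta r^{1+\alpha-k}\qquad\text{for }k\ge2,\ t\ge T_0/16 .
\end{equation}
Since $f_0$ is regular, these bounds also hold down to $t=0$, with constants depending on $f_0$. Away from the pins we argue in the same way with graphs over tangent planes. Thus $f=f_*+u$ is a pinned flow, and the bounds on $\nabla^kA$ in (a) hold for $t\ge T_0/16$.

\step{4}{The velocity.}
Let $\zeta=\chi(t)\eta(x)$, where $\chi=0$ for $t\le T_0/8$, $\chi=1$ for $t\ge T_0/4$, and $\eta$ is supported in $B_3$ and equals $1$ on $B_2$. For small $h>0$, the quotient $w=(u(\cdot,t)-u(\cdot,t-h))/h$ solves $\Pp w=0$, where the $c_k$ are means of partial derivatives of \eqref{eq:N}. They satisfy \eqref{eq:P}. Now $\Pp(\zeta w)$ is the sum of $\chi'\eta w$ and of terms supported in $B_3\setminus B_2$. The first has $Y$-norm at most $C\|\partial_tu\|_Y\le C\delta$. The others have $Y$-norm at most $C\delta$ by Step 3. So \eqref{eq:pert} gives $\|\zeta w\|_X\le C\delta$. Letting $h\to0$ we find
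\[
|\partial_tu|+r|D\partial_tu|\le C\delta r\qquad\text{on }B_2\times[T_0/4,T_0].
\]
Since $-\WW$ is the normal part of $(0,\partial_tu)$, this completes the proof of (a).

\step{5}{Improved curvature bounds.}
Assume the hypotheses of (b). We write $o(1)$ for quantities that tend to zero with $\eps_1$, uniformly in $f_0$ and $t_1$. Let $T_0/16\le t\le t_1$. Interpolating between the $L^2$-bound for $A$ and Step 3 gives $\nabla^kA=o(1)$ on $\{d\ge1/2\}$ for every $k$. In particular, $\partial_tu=o(1)$ on $B_4\setminus B_1$.

By \eqref{P} there are linear functions $\ell_t$ with $\sup_{B_4}|u(\cdot,t)-\ell_t|=o(1)$. Comparing them on $B_4\setminus B_1$ shows that $\ell_t-\ell_{t_1}=o(1)$. Hence $\bar u=u-\ell_{t_1}$ is uniformly $o(1)$ on $B_4\times[T_0/16,t_1]$.

Every term of \eqref{eq:N} contains a derivative of $u$ of order at least two. So $\Pp\bar u=0$ for an operator \eqref{eq:P} with $c_1=0$. As before, $\Pp(\zeta\bar u)$ consists of $\chi'\eta\bar u$ and of terms supported in $B_3\setminus B_2$. Both are $o(1)$ in $Y_{t_1}$, by interpolation. For the first we use $r|D\bar u|+r^4|\partial_t\bar u|\le C$, and for the others we use Step 3. Thus \eqref{eq:pert} gives
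\[
|D^2u(\cdot,t_1)|\le o(1)\,r^{\alpha-1}\qquad\text{on }B_2 .
\]
Interpolating with \eqref{eq:higher} at scale $r$, we conclude that $|\nabla^kA|\le o(1)\min\{d,1\}^{\alpha-1-k}$ on $\Sigma\setminus P$ at time $t_1$, for $k\le6$. For small $\eps_1$ this implies \eqref{eq:flat} with $\lambda=2$.

\step{6}{Separation of the pins.}
Suppose that the two closest pins $p\ne p'$ have intrinsic distance $L<40$ at time $t_1$. A shortest path between them contains no other pin, and $d=\min\{s,L-s\}$ at arclength $s$. As a curve in $\R^n$, this geodesic has curvature at most $|A|$, so its total curvature is at most $C\delta$. Hence $0<|f(p)-f(p')|<40$. This contradicts the hypothesis, because the pins do not move.
\end{proof}

\begin{lemma}[Normal parametrization and energy]\label{lem:energy}
A pinned flow on an open interval becomes normal after a time-dependent reparametrization. If $\varphi\in C^2(\R^n)$ is constant near each point of $f(P)$, then
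\begin{equation}\label{eq:localenergy}
\begin{aligned}
\frac d{dt}\int\varphi(f)|A|^2\,d\mu={}&-2\int\varphi(f)|\WW|^2\,d\mu\\
&+\int\WW\star\big(D\varphi\star\nabla A+D\varphi\star A\star A+D^2\varphi\star A\big)\,d\mu .
\end{aligned}
\end{equation}
In particular, $\frac d{dt}\E=-2\int|\WW|^2d\mu$. If the interval and $\E$ are bounded, then so is the area, and
\begin{equation}\label{eq:measure}
\Big|\int\varphi\,d\nu_{f_t}-\int\varphi\,d\nu_{f_s}\Big|\le C'\|\varphi\|_{C^1}|t-s|^{1/2}\qquad\text{for all }\varphi\in C^1(\R^n).
\end{equation}
Here $C'$ depends only on these two bounds and on the area at one time.
\end{lemma}

\begin{proof}
By Corollary \ref{cor:forward}, the flow agrees locally in time with a rescaled solution from Theorem \ref{thm:local}. So $|\WW|=O(d)$, locally uniformly in time. Along a normal trajectory near a pin $p$, the function $\log|f-f(p)|$ is therefore Lipschitz in $t$. Such trajectories neither reach nor leave $P$, and they define the required reparametrization.

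For a normal velocity $V$ one has $\partial_t(|A|^2d\mu)=(2\langle A,\nabla^2V\rangle+A\star A\star A\star V)\,d\mu$; see \cite{KS2}. We multiply by $\eta_s\varphi(f)$, with $\eta_s$ as in the proof of Lemma \ref{lem:L2}, and integrate by parts twice. The terms in which the cutoff is not differentiated add up to the first variation $2\langle\WW,V\rangle$. The terms with derivatives of $\eta_s$ are $O(s^\alpha)$, since $|V|=O(s)$, $|A|=O(s^{\alpha-1})$ and $|\nabla A|=O(s^{\alpha-2})$ on their support. This proves \eqref{eq:localenergy}.

In the same way, $\frac d{dt}\int\varphi(f)\,d\mu=\int\langle\varphi H-D\varphi,\WW\rangle\,d\mu$ for every $\varphi\in C^1$. Since $2\iint|\WW|^2\le\sup\E$, the Cauchy--Schwarz inequality gives first the area bound and then \eqref{eq:measure}.
\end{proof}

By Corollary \ref{cor:forward}, the local solutions can be joined. Every regular surface $f_0$ thus has a \emph{maximal flow}. It is a normal pinned flow on an interval $(0,T_m)$, and for small $t$ it is a reparametrization of a rescaled solution from Theorem \ref{thm:local}.

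\subsection{A Lower Bound for the Lifespan}

We now fix $\delta=\delta(n,\bar m,\alpha)$. It is taken so small that the preceding results apply also with $C\delta$ in place of $\delta$, and that $C\delta\le1/4$, for the finitely many constants $C$ occurring in front of $\delta$ below. These constants do not depend on $\delta$. The next lemma replaces the local energy estimate of \cite{KS2}.

\begin{lemma}[Propagation of small energy]\label{lem:kappa}
Let $f$ be the maximal flow of a regular surface $f_0$, and let distinct points of $f_0(P)$ have distance at least $R$. Suppose that $\tau<T_m$, $\tau\le R^4$, and that $f_t$ is $(\delta,t^{1/4})$-flat for $0<t<\tau$. Then
\[
\kappa(f_t,R)\le C_*\,\kappa(f_0,R)\qquad\text{for }0\le t\le\tau,
\]
where $C_*\ge1$ depends only on $n$.
\end{lemma}

\begin{proof}
Fix $y\in\R^n$. Take a standard cutoff that equals $1$ on $\BB_{2R}(y)$ and is supported in $\BB_{3R}(y)$. We modify it in the disjoint balls $\BB_{R/4}(z)$, $z\in f_0(P)$, so that it is constant on each $\BB_{R/8}(z)$. The result $\gamma$ equals $1$ on $\BB_R(y)$, is supported in $\BB_{4R}(y)$, and satisfies $0\le\gamma\le1$ and $|D^j\gamma|\le CR^{-j}$ for $j=1,2$.

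Let $\chi$ be a cutoff that vanishes on the balls $\BB_{R/16}(z)$ and equals $1$ outside the balls $\BB_{R/8}(z)$. Put $\zeta=(\gamma\chi)\circ f$. On the support of $\zeta$ we have $d\ge R/16$, and hence $|A|\le16\,t^{-1/4}$.

We integrate Simons' identity $\Delta A=\nabla^2H+A\star A\star A$ against $\zeta^2A$, use the Codazzi equation, and integrate $\Delta H=\WW+A\star A\star A$ against $\zeta^2H$. This gives
\[
\int\zeta^2|\nabla A|^2\le C\int\big(\zeta^2|\WW||A|+\zeta^2|A|^4+|\nabla\zeta|^2|A|^2\big).
\]
Now take $\varphi=\gamma^4$ in \eqref{eq:localenergy}. The error terms are supported where $\chi=1$. By Young's inequality and a covering of $\BB_{4R}(y)$,
\begin{align*}
\frac d{dt}\int\gamma^4|A|^2&\le-\int\gamma^4|\WW|^2+\frac C{R^2}\int\zeta^2\big(|\nabla A|^2+|A|^4\big)+\frac C{R^4}\kappa(f_t,R)\\
&\le C\big(R^{-4}+R^{-2}t^{-1/2}\big)\kappa(f_t,R).
\end{align*}
We integrate in time, take the supremum over $y$, and apply Gronwall's lemma. The coefficient has integral at most $C$ over $(0,R^4)$.
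\end{proof}

We set $\eps_0=\eps_1/(2C_*)$.

\begin{thm}[Lifespan]\label{thm:life}
Let $f_0$ be a regular surface satisfying \eqref{eq:R}, and put $T=(R/40)^4$. Then $T_m>T$. For $0<t<T$ the surface $f_t$ is $(\delta,t^{1/4})$-flat and satisfies \eqref{eq:smoothing}, and
\begin{equation}\label{eq:speed}
|\partial_tf|\le C\delta\,t^{-3/4},\qquad d_F(f_t,f_0)\le C\delta\,t^{1/4}.
\end{equation}
\end{thm}

\begin{proof}
\step{1}{Setup.}
Let $T_b$ be the supremum of all $\tau\le\min\{T_m,T\}$ such that $\kappa(f_t,R)\le\eps_1$ on $[0,\tau)$. The measures $(f_t)_\#(|A|^2\mu)$ are weakly continuous on $[0,T_m)$, so $\kappa(f_t,R)$ is upper semicontinuous in $t$. In particular, $T_b>0$.

\step{2}{Iterated doubling.}
Suppose that $f_a$ is $(\delta,\lambda)$-flat and $40\lambda\le R$. We claim that
\begin{equation}\label{eq:doubling}
f_t\text{ is $(\delta,2\lambda)$-flat for }a+\tfrac12T_0\lambda^4\le t<T_b .
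\end{equation}
To see this, divide $[a,t]$ into intervals of length between $T_0\lambda^4/2$ and $T_0\lambda^4$, and apply the rescaled Theorem \ref{thm:local}(b) on each of them in turn.

Choose $\lambda_0>0$ so small that $f_t$ is $(\delta,\lambda_0)$-flat for $0\le t\le\lambda_0^4$, and put $\lambda_j=2^j\lambda_0$. By induction, $f_t$ is $(\delta,\lambda_{j+1})$-flat for $\lambda_j^4\le t<T_b$. Indeed, if this range is nonempty then $40\lambda_j\le R$, and \eqref{eq:doubling} applies with $\lambda=\lambda_j$. We take $a=0$ for $j=0$ and $a=\lambda_j^4/16$ for $j\ge1$. It follows that $f_t$ is $(\delta,t^{1/4})$-flat for all $0<t<T_b$. This conclusion no longer involves $\lambda_0$.

\step{3}{Conclusion.}
Restarting from a time close to $T_b$ shows that $T_m>T_b$. Lemma \ref{lem:kappa} gives $\kappa(f_{T_b},R)\le\eps_1/2$. By upper semicontinuity, this forces $T_b=T$.

For $0<t<T$ we apply Theorem \ref{thm:local}(a) at the scale $(t/2)^{1/4}$, with initial time $t-T_0t/2\ge t/2$. This gives \eqref{eq:smoothing} and the first bound in \eqref{eq:speed}. The second follows by integration.
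\end{proof}

\subsection{Finite-Energy Initial Data}

\begin{thm}[Existence]\label{thm:exist}
Parts (a)--(c) of Theorem \ref{thm:main1} hold.
\end{thm}

\begin{proof}
\step{1}{Approximation.}
Let $f_0^j$ be the regular surfaces from Lemma \ref{lem:approx}. They agree with $f_0$ on $P$, and $\limsup_j\kappa(f_0^j,R')\le\kappa(f_0,R')$ for every $R'>0$. So Theorem \ref{thm:life} applies to their maximal flows $f^j$ when $j$ is large.

\step{2}{Convergence.}
Put $t_*=T/2$ and fix a large $i$. By \eqref{eq:speed}, $d_F(f^i_{t_*},f^j_{t_*})\le C\delta t_*^{1/4}$ for $j\ge i$. We compose each $f^j$ with the time-independent reparametrization from Lemma \ref{lem:match}. Then $f^j_{t_*}=f^i_{t_*}+w_j$, where the $w_j$ satisfy \eqref{eq:w} and are bounded in $C^k_{\rm loc}(\Sigma\setminus P)$ for every $k$.

By \eqref{eq:smoothing}, $|\partial_tg|\le2|A||\WW|\le C/t$. Hence the metrics $g^j_t$, and their distances to $P$, are uniformly comparable on compact subintervals of $(0,T)$. There the $f^j$ are uniformly Lipschitz. Away from $P$, all covariant derivatives of $A$ and of $\partial_tg$ are bounded. Integrating from $t_*$ bounds the metrics, and then the maps $f^j$, in $C^k_{\rm loc}((\Sigma\setminus P)\times(0,T))$ for every $k$. A subsequence therefore converges to a map $f$, locally uniformly on $\Sigma\times(0,T)$ and smoothly off $P$.

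Near a point $(p,t_0)\in P\times(0,T)$, the proof of Theorem \ref{thm:local} represents each $f^j$ as a graph over a space-time neighbourhood of fixed size, with uniform bounds \eqref{eq:higher}. The coordinates $x$ are uniformly bi-Lipschitz in space and Lipschitz in time. These representations pass to the limit. So $f$ is a normal pinned flow, and it satisfies \eqref{eq:smoothing} and \eqref{eq:speed}.

\step{3}{The initial value.}
The first condition in \eqref{IC} follows from \eqref{eq:speed}. For $R'\le R$ and $t<\min\{T,R'^4\}$, Lemma \ref{lem:kappa} gives
\[
\kappa(f_t,R'/2)\le\liminf_j\kappa(f^j_t,R')\le C_*\,\kappa(f_0,R').
\]
This proves the second condition. Estimate \eqref{eq:measure} holds for $f^j$ with $s=0$, uniformly in $j$, and so $\nu_{f_t}\to\nu_{f_0}$. By Fatou's lemma, $\E(f_t)\le\lim_j\E(f_0^j)=\E(f_0)$. Lemma \ref{lem:lsc} then gives $\E(f_t)\to\E(f_0)$ as $t\searrow0$. The energy identity follows from Lemma \ref{lem:energy}.
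\end{proof}

\begin{thm}[Uniqueness]\label{thm:unique}
Part (d) of Theorem \ref{thm:main1} holds.
\end{thm}

\begin{proof}
Let $f,\tilde f$ start from $f_0$. We choose $\alpha<\alpha_0$ below both exponents. By Lemma \ref{lem:energy} we may assume that both flows are normal. By \eqref{IC}, both agree with $f_0$ on $P$.

\step{1}{A priori estimates.}
By \eqref{IC} there is an $R>0$ such that \eqref{eq:R} holds for $f_s$ and $\tilde f_s$ for all small $s$. We apply Theorem \ref{thm:life} to these surfaces, identify the resulting flows with $f$ and $\tilde f$ by Corollary \ref{cor:forward}, and let $s\to0$. It follows that on some interval $(0,\tau]$ both flows are $(\delta,t^{1/4})$-flat and have speed at most $C\delta t^{-3/4}$. Covering the images by finitely many balls of radius $R$ shows that $\E$ is bounded on $(0,\tau]$. By Lemma \ref{lem:energy}, so is the area.

\step{2}{The distance of the two flows.}
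By the speed bound, $f_t$ and $\tilde f_t$ converge uniformly as $t\searrow0$. By \eqref{IC}, the two limits have $d_F$-distance zero. Let $t_j\searrow0$. We can therefore choose homeomorphisms $\phi_j$ that fix each pin and satisfy
\[
|\tilde f_t\circ\phi_j-f_t|\le C\delta\,t^{1/4}\qquad\text{for }t_j\le t\le\tau .
\]
Lemma \ref{lem:match} gives $\tilde f_t\circ\psi_{j,t}=f_t+w_j$ on this interval, with $|w_j|\le Ct^{1/4}$. By Lemma \ref{lem:L2} with $\lambda=t^{1/4}$,
\[
\int_\Sigma|w_j(\cdot,t)|^2\,d\mu\le C'\,t_j^{1/2}\,(t/t_j)^{C\delta},
\]
where $C'$ depends on the area bound. Since $C\delta\le1/4$, the right-hand side tends to zero as $j\to\infty$.

\step{3}{The reparametrization.}
For fixed $t$, the maps $\psi_{j,t}$ are uniformly bi-Lipschitz from $g_t$ to $\tilde g_t$. A subsequence converges to a homeomorphism $\psi_t$ that fixes each pin and satisfies $\tilde f_t\circ\psi_t=f_t$. This identity shows that $\psi_t$ is a reparametrization. By Corollary \ref{cor:forward}, $\tilde f_s\circ\psi_t=f_s$ for all $s\ge t$ at which both flows exist. In particular, all $\psi_t$ are isometries from $g_\tau$ to $\tilde g_\tau$. Along a sequence $t\to0$ they converge to a reparametrization $\psi$, and $\tilde f_s\circ\psi=f_s$ for all such $s>0$.
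\end{proof}

\section{Global Existence}\label{sec:global}

We use the following compactness theorem of Chen and Li. It is \cite[Theorem 1]{CL}, together with the description of the convergence given there.

\begin{thm}[Chen--Li]\label{thm:CL}
Let $f_k$ be weak branched immersions of a closed connected oriented surface, with respect to arbitrary conformal structures. Suppose that their areas and Willmore energies are bounded and that their images meet a fixed ball. Then, along a subsequence, either $f_k$ converges to a point or the following holds. There is a weak branched immersion $h$ of a closed, possibly disconnected surface $\Sigma'$, the normalization of a nodal surface, such that the areas of the $f_k$ converge to the area of $h$. Moreover, there are embeddings $\phi_k$, defined on domains that exhaust the complement of a finite set in $\Sigma'$, such that $f_k\circ\phi_k\to h$ weakly in $W^{2,2}_{\rm loc}$ on that complement.
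\end{thm}

In the second case the convergence is strong in $W^{1,2}_{\rm loc}$ and no area is lost, so $\nu_{f_k}\to\nu_h$.

\begin{proof}[Proof of Theorem \ref{thm:main2}]
\step{1}{Uniform constants.}
By the Li--Yau inequality for integral varifolds \cite[Appendix A]{KS3}, every multiplicity of a weak branched immersion is at most $\W/4\pi\le\E/8\pi$. We take $\bar m=\E(f_0)/8\pi$ and $\alpha=\alpha_0/2$. Then one constant $\eps_0$ serves for all surfaces with total curvature at most $\E(f_0)$.

\step{2}{Concentration at a singular time.}
We extend the flow from Theorem \ref{thm:main1} to its maximal interval $(0,\tau_1)$, and suppose that $\tau_1<\infty$. Let $t_k\nearrow\tau_1$ and $R_k=40(\tau_1-t_k)^{1/4}$. The finite set $f_t(P)$ does not depend on $t$, so the second condition in \eqref{eq:R} holds for $R_k$ when $k$ is large. By Theorem \ref{thm:life} and the maximality of $\tau_1$, the first condition must fail for $f_{t_k}$. Hence there are points $y_k$ with
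\begin{equation}\label{eq:conc}
\int_{f_{t_k}^{-1}(\BB_{R_k}(y_k))}|A|^2\,d\mu\ge\eps_0 .
\end{equation}
We may assume that $y_k\to y\in\R^n\cup\{\infty\}$.

\step{3}{The limit surface.}
We apply Lemma \ref{lem:energy} to each component of $\Sigma$. Its area stays bounded, and its image measure converges as $t\nearrow\tau_1$. We discard the components whose limit measure is zero. Each remaining component meets a fixed ball. It cannot converge to a point, because the identity $2\int d\mu=-\int\langle H,f-f(q)\rangle\,d\mu$ bounds its area by $\W$ times the square of its diameter. Theorem \ref{thm:CL}, applied along a subsequence of $t_k$, therefore gives a weak branched immersion $f_{\tau_1}$ with
\[
\nu_{f_t}\to\nu_{f_{\tau_1}}\qquad\text{as }t\nearrow\tau_1 .
\]

\step{4}{The energy drop.}
Let $U$ be open with compact closure in $\R^n\setminus\{y\}$. For large $k$ it is disjoint from $\BB_{R_k}(y_k)$. By Lemma \ref{lem:lsc} and \eqref{eq:conc},
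\[
\int_{f_{\tau_1}^{-1}(U)}|A|^2\,d\mu\le\lim_{t\nearrow\tau_1}\E(f_t)-\eps_0 .
\]
The fibres of $f_{\tau_1}$ are null sets. Exhausting $\R^n\setminus\{y\}$ by such sets $U$ therefore gives (c).

\step{5}{Iteration.}
We apply Theorem \ref{thm:main1} to $f_{\tau_1}$, with any finite set of pins containing its branch points, and repeat Steps 2--4. If the surface is empty, it stays empty. The total curvature never increases, and it drops by at least $\eps_0$ at each singular time. So after at most $\E(f_0)/\eps_0$ restarts the maximal interval is infinite. Assertions (a) and (b) follow from Theorem \ref{thm:main1}, Lemma \ref{lem:energy} and Step 3.
\end{proof}

\section{Appendix}

The first lemma uses the mollification argument of Schoen and Uhlenbeck \cite{SU}. For surfaces without branch points, see also \cite{LMR}.

\begin{lemma}[Approximation]\label{lem:approx}
Let $f_0$ be a weak branched immersion and $P$ a finite set containing its branch points. There are regular surfaces $f^j_0$, with the same values and multiplicities on $P$, such that $f_0^j\to f_0$ uniformly. Moreover, $\mu^j\to\mu$ and $|A^j|^2\mu^j\to|A|^2\mu$ in total variation on $\Sigma$.
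\end{lemma}

\begin{proof}
Near $p\in P$ we use the coordinate $x=z^m\in C_m$. By \eqref{eq:KL}, $g=m^{-2}e^{2v_0}|dx|^2$, and so $|D^2f_0|\le C(|A|+|Dv_0|)$. In this proof constants may depend on $f_0$. The Dirichlet integral is conformally invariant, so $D^2f_0\in L^2$ on the cone. Let $\bar g$ be a metric that is smooth off $P$ and equals $|dx|^2$ near $P$. Then $f_0\in W^{2,2}\cap W^{1,\infty}$ with respect to $\bar g$, and $g$ is comparable to $\bar g$.

Let $f^\sigma$ be the mollification of $f_0$ at scale $\sigma$. It is formed with an even kernel and a fixed partition of unity, using the coordinate $x$ near the pins, and it is defined outside the discs $\overline{B_\sigma}$. By Poincar\'e's inequality, the mean of $|df_0-df^\sigma(q)|$ over the disc of radius $\sigma$ about $q$ tends to zero as $\sigma\to0$, uniformly in $q$. Hence the differentials $df^\sigma$ are uniformly bounded and uniformly nondegenerate.

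At a pin $p$, let $\ell$ be given by \eqref{P} for $f_0-f_0(p)$ on $B_{5\sigma}$. It is uniformly nondegenerate for the same reason. On $\{2\sigma\le r\le4\sigma\}$, inequality \eqref{P} gives
\[
\sigma^{-1}|f^\sigma-f_0(p)-\ell|+|D(f^\sigma-\ell)|+\sigma|D^2f^\sigma|\le C\|D^2f_0\|_{L^2(B_{5\sigma})}\to0 .
\]
We join $f^\sigma$ to $f_0(p)+\ell$ by a cutoff in this annulus. The resulting map is an $m$-fold plane near $p$, so it is a regular surface. As $\sigma\to0$ these maps converge to $f_0$ in $W^{2,2}$ with respect to $\bar g$, with uniformly bounded and nondegenerate differentials. This implies the assertions.
\end{proof}

\begin{lemma}[Lower semicontinuity]\label{lem:lsc}
Let $f_k$ and $f$ be weak branched immersions, possibly of different surfaces, with $\nu_{f_k}\to\nu_f$ and $\sup_k\E(f_k)<\infty$. Then for every open $U\subset\R^n$,
\[
\int_{f^{-1}(U)}|A|^2\,d\mu\le\liminf_{k\to\infty}\int_{f_k^{-1}(U)}|A_k|^2\,d\mu_k .
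\]
\end{lemma}

\begin{proof}
Integration by parts shows that a weak branched immersion defines an integral curvature varifold in the sense of Hutchinson \cite{Hut}. Its generalized curvature at a point is the mean of the curvatures of the sheets through that point.

These curvatures agree almost everywhere. Indeed, up to a null set, $\Sigma$ is a countable union of measurable pieces on which the immersion coincides with a $C^1$ embedding and the tangent plane coincides with a $C^1$ map. Almost everywhere on the intersection of the images of two pieces, the two tangent planes agree. Hence so do their tangential derivatives, at almost every point of that intersection. The integrals in the lemma are therefore the curvature energies in $U$ of the associated varifolds.

By Allard's compactness theorem \cite{All}, the varifolds of the $f_k$ subconverge to an integral varifold. It has weight $\nu_f$, so it is the varifold of $f$. The $L^2$-norm of the generalized second fundamental form is lower semicontinuous under varifold convergence \cite[Theorem 5.3.2]{Hut}, which proves the lemma.
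\end{proof}

\end{document}
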